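\documentclass[12pt]{amsart}

\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\epsilon}

\begin{document}

\title{Escape rates for Teichm\"uller discs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the leading term of the rate at which Teichm\"uller geodesics from an arbitrary translation surface enter a small neighbourhood of the cusp. As an application we extend Hensley's formula for the Hausdorff dimension of badly approximable numbers to every translation surface, and so to every rational billiard.
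\end{abstract}

\maketitle

\section{Introduction}

A direction on a translation surface is $\e$-badly approximable if no saddle connection becomes shorter than $\e$ along the corresponding Teichm\"uller geodesic. These directions form the survivor set of an open system, whose hole is the thin part of the stratum. For the torus, Hensley \cite{Hen} proved that their Hausdorff codimension is asymptotic to $3\e^2/\pi^2$. Simmons \cite{Sim} found the analogous formula for matrices, and Marchese \cite{Mar} for non-uniform Fuchsian lattices, the setting of Veech surfaces. Kleinbock and Mirzadeh \cite[\S 9.1]{KM} discuss the general expectation on homogeneous spaces.

Much less has been shown for a general translation surface. The union of the survivor sets over $\e>0$ has full dimension, by Kleinbock and Weiss \cite{KW}, and is winning, by Chaika, Cheung and Masur \cite{CCM}. For fixed $\e$ the closest work we know is that of Marchese, Trevi\~no and Weil \cite{MTW}. They bound the codimension below by a multiple of $\e^2/|\log\e|$ and above by a multiple of $\e^\beta/|\log\e|$, for some $0<\beta\leq 1$. This leaves even the power of $\e$ undetermined.

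Here we find both the power and the constant, for every surface. We also obtain the escape rate, and the limit law for the deepest excursion into the cusp.

The strategy comes from the work of Ferguson and Pollicott \cite{FP} on conformal repellers. One treats the hole as a singular perturbation of a transfer operator, and controls it in a norm adapted to the hole. To first order the leading eigenvalue then drops by the mass entering the hole, and dividing by the Lyapunov exponent gives the loss of dimension. In our setting no spectral gap is available for an individual surface. We replace the eigenfunction by a supersolution and a subsolution, built from the equidistribution and isolation theorems of Eskin, Mirzakhani and Mohammadi \cite{EMM}. Those theorems have no rate, so they cannot be applied to a shrinking hole. We avoid this by detecting each excursion when its saddle connection still has length about one, using test functions independent of $\e$. The use of \cite{EMM} to study directions on a fixed surface follows \cite{CE,AAEKMU}, and the counting of saddle connections by averaging follows \cite{EMa}.

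Let $\cH$ be a stratum of translation surfaces of area one.\footnote{Marked points are allowed. The results we quote extend to them by passing to a branched cover on which they become zeros.} The group $G=SL(2,\R)$ acts on $\cH$, and we write
\[
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
r_\theta=\begin{pmatrix}\cos\theta&-\sin\theta\\ \sin\theta&\cos\theta\end{pmatrix},\qquad
u_s=\begin{pmatrix}1&-s\\0&1\end{pmatrix}.
\]
For $y\in\cH$, let $\ell(y)$ be the length of a shortest saddle connection. Let $Z(y)\subset\R^2$ consist of those holonomy vectors of saddle connections which are shortest in their direction, each counted once. Thus $Z(y)=-Z(y)$ and $Z(gy)=gZ(y)$.

Fix $x\in\cH$. By \cite{EMi,EMM} the orbit closure $\cM=\overline{Gx}$ is an affine invariant submanifold, and carries a natural $G$-invariant probability measure $\mu$. Let $c=c(\cM)\in(0,\infty)$ be the Siegel--Veech constant \cite{Vee} of $Z$, defined by
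\begin{equation}\label{SV}
\int_{\cM}\sum_{v\in Z(y)}\psi(v)\,d\mu(y)=c\int_{\R^2}\psi\qquad\text{for }\psi\in C_c(\R^2\setminus\{0\}).
\end{equation}
Writing $|\cdot|$ for Lebesgue measure, the proportion of directions surviving until time $t$ is
\[
P_\e(x,t)=\frac{1}{2\pi}\big|\{\theta\in[0,2\pi):\ \ell(g_\tau r_\theta x)\geq\e\text{ for }0\leq\tau\leq t\}\big|.
\]
We begin with an estimate for this quantity which is valid at all times.

\begin{thm}\label{escape}
Let $x$ be any translation surface of area one, and let $\eta>0$. For all sufficiently small $\e$ and all $t\geq0$,
\[
(1-\eta)\,e^{-(c+\eta)\e^2t}\leq P_\e(x,t)\leq(1+\eta)\,e^{-(c-\eta)\e^2t}.
\]
In particular, the upper and lower limits of $-t^{-1}\log P_\e(x,t)$ as $t\to\infty$ are both $c\e^2+o(\e^2)$.
\end{thm}

Taking $\e^2=\lambda/t$ gives a distributional counterpart of Masur's logarithm law \cite{Mas}. For continued fractions and for Fuchsian groups, such laws are due to Galambos \cite{Gal} and to Jaerisch, Kesseb\"ohmer and Stratmann \cite{JKS} respectively.

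\begin{cor}
For every $x\in\cH$ and $\lambda>0$,
\[
\lim_{t\to\infty}\frac1{2\pi}\Big|\Big\{\theta:\ t\min_{0\leq\tau\leq t}\ell(g_\tau r_\theta x)^2\geq\lambda\Big\}\Big|=e^{-c\lambda}.
\]
\end{cor}

Our main application is to the set of $\e$-badly approximable directions,
\[
J_\e(x)=\{\theta\in[0,2\pi):\ \ell(g_tr_\theta x)\geq\e\text{ for all }t\geq0\}.
\]
We write $\widetilde J_\e(x)$ for the larger set in which the inequality is required only for all sufficiently large $t$.

\begin{thm}\label{dimension}
Let $x$ be any translation surface of area one. Then
\[
\lim_{\e\to0}\frac{1-\dim_HJ_\e(x)}{\e^2}=\frac c2 .
\]
The same formula holds for $\dim_H\widetilde J_\e(x)$ and for the upper box dimension of $J_\e(x)$.
\end{thm}

One may also let the surface vary. The next statement applies in particular to each connected component of a stratum. Here $\dim\cM$ is the real dimension.

\begin{thm}\label{ambient}
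Let $\cM_\e=\{y\in\cM:\ \ell(g_ty)\geq\e\text{ for all }t\geq0\}$. Then
\[
\lim_{\e\to0}\frac{\dim\cM-\dim_H\cM_\e}{\e^2}=\frac c2 .
\]
\end{thm}

\begin{remark}
Since the proofs use \cite{EMM}, they give no rate of convergence. A bound which is uniform over the stratum is given in Remark \ref{uniform}.
\end{remark}

Section 2 works out some special cases. In section 3 we establish recurrence and equidistribution estimates, and define the perturbed operators. Section 4 computes the mass which they lose in one step, and section 5 deduces the analogue of Theorem \ref{escape} for horocycle arcs. Theorems \ref{escape}, \ref{dimension} and \ref{ambient} are then proved in sections 6, 7 and 8.

\section{Examples}

We describe two families to which the theorems apply.

\subsection{Rational billiards}

A polygon whose angles are rational multiples of $\pi$ unfolds to a translation surface. If we mark the images of the vertices, its saddle connections correspond to the billiard trajectories joining two vertices. Such surfaces typically form a null set in their stratum, so a statement about almost every surface would say nothing about them. Theorems \ref{escape} and \ref{dimension} apply to each one, after normalising the area.

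\subsection{Tori with marked points}

Let $x$ be $\R^2/\Z^2$ with the origin marked. Then $Z$ is the set of primitive lattice vectors, and $c=6/\pi^2$. Since $\inf_t|g_t(a,b)|^2=2|ab|$, Theorem \ref{dimension} with $\kappa=\e^2/2$ gives
\[
\dim_H\{\alpha:\ \liminf_{q\to\infty}q\|q\alpha\|\geq\kappa\}=1-\frac{6}{\pi^2}\kappa+o(\kappa),
\]
in agreement with \cite{Hen}.

Now mark the point $(\xi,0)$ as well, where $\xi$ is irrational. Its $SL(2,\Z)$-orbit is dense in the torus, so $\cM$ is the whole stratum of twice marked tori. Each of the two families of saddle connections between distinct marked points contributes $1$ to $c$. Hence, for every irrational $\xi$, the set of $\alpha$ satisfying both
\[
\liminf_{q\to\infty}q\|q\alpha\|\geq\kappa\quad\text{and}\quad\liminf_{|q|\to\infty}|q|\,\|q\alpha-\xi\|\geq\kappa
\]
has Hausdorff dimension $1-(2+6/\pi^2)\kappa+o(\kappa)$.

\section{Recurrence properties of the averaging operator}

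From now on $\cM$ is fixed. Unless stated otherwise, $C$ denotes a positive constant depending only on $\cH$ and $\cM$, whose value may vary. Further dependence is shown by a subscript. We shall often use the identities
\begin{equation}\label{commute}
g_tu_s=u_{e^{2t}s}\,g_t,\qquad
g_tr_\alpha=\begin{pmatrix}\cos\alpha&0\\ e^{-2t}\sin\alpha&\sec\alpha\end{pmatrix}g_tu_{\tan\alpha}.
\end{equation}
Put
\[
V=1+\ell^{-6/5},\qquad A_tw(y)=\frac1{2\pi}\int_0^{2\pi}w(g_tr_\theta y)\,d\theta .
\]
The function $\ell$ is continuous and bounded, and the sets $\{\ell\geq\delta\}$ are compact for $\delta>0$.

The first result we quote combines \cite[Theorem 5.1]{EMa} and \cite[Lemma 2.10]{Ath}; see also \cite[\S 6]{AG}.

\begin{prop}[Eskin, Masur; Athreya]\label{EMA}
\
\begin{enumerate}
\item For each $r>0$, any $y\in\cH$ has at most $C_r\ell(y)^{-11/10}$ saddle connections of length at most $r$.
\item There are a constant $C$ and a neighbourhood $U$ of the identity in $G$ with the following property. For each $t>0$ there is a function $V_t$ on $\cH$ such that $C_t^{-1}V\leq V_t\leq C_tV$,
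\[
V_t(gy)\leq CV_t(y)\ \text{ for }g\in U,\qquad A_tV_t\leq Ce^{-t/2}V_t+C_t .
\]
\end{enumerate}
\end{prop}

The second consists of Theorem 2.11 and Proposition 2.13 of \cite{EMM}.

\begin{prop}[Eskin, Mirzakhani, Mohammadi]\label{EMMprop}
\
\begin{enumerate}
\item Let $\phi\in C_c(\cM)$ and $\eta>0$. There is a finite union $\cN$ of affine invariant submanifolds properly contained in $\cM$ with the following property. For each compact $Q\subset\cM\setminus\cN$ and all sufficiently large $\tau$,
\[
\sup_{y\in Q}\left|\frac1\tau\int_0^\tau\!\!\int_0^1\phi(g_tu_sy)\,ds\,dt-\mu(\phi)\right|<\eta .
\]
\item For each affine invariant submanifold $\cN$ there is a function $f_\cN:\cH\to[1,\infty]$ with the following properties. It is bounded on compact subsets of $\cH\setminus\cN$, and the closure of each set $\{f_\cN\leq L\}$ is a compact subset of $\cH\setminus\cN$. We have $f_\cN(gy)\leq C_\cN f_\cN(y)$ for $g$ in a neighbourhood of the identity. Finally, for each $\delta>0$ we have $A_tf_\cN\leq\delta f_\cN+C_\cN$ for all sufficiently large $t$.
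\end{enumerate}
\end{prop}

\subsection{Drift functions}

The following condition takes the place of a Lasota--Yorke inequality. We call $F:\cH\to[1,\infty]$ a \emph{drift function} if
\begin{enumerate}
\item[(D1)] for each compact $\Omega\subset G$ we have $F(gy)\leq C_{F,\Omega}F(y)$ for all $g\in\Omega$ and $y\in\cH$;
\item[(D2)] there is $\gamma>0$ such that for all $y\in\cH$ and $t\geq0$,
\[
\int_0^1F(g_tu_sy)\,ds\leq C_F\big(1+e^{-\gamma t}F(y)\big).
\]
\end{enumerate}
A finite sum of drift functions is a drift function. If $m=e^{2t}$ is an integer, then (D1), (D2) and \eqref{commute} give
\begin{equation}\label{discrete}
\frac1m\sum_{k=0}^{m-1}F(g_tu_{k/m}y)\leq C_F\big(1+e^{-\gamma t}F(y)\big).
\end{equation}

\begin{lemma}\label{drift}
The functions $V$ and $f_\cN$ are drift functions.
\end{lemma}

\begin{proof}
Property (D1) is immediate. Let $m=e^{2\tau}$ be an integer, and let $F$ be $V_\tau$ or $f_\cN$. The constants in (D1) for $F$ do not depend on $\tau$. The two identities in \eqref{commute} therefore give
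\[
\frac1m\sum_{k=0}^{m-1}F(g_\tau u_{k/m}y)\leq C_1\int_0^1F(g_\tau u_sy)\,ds\leq C_2A_\tau F(y),
\]
with $C_1,C_2$ independent of $\tau$. Fix $\tau$ so large that the right side is at most $F(y)/2+b$, for some constant $b$. By iteration,
\[
m^{-j}\sum_{k=0}^{m^j-1}F(g_{j\tau}u_{k/m^j}y)\leq2^{-j}F(y)+2b .
\]
With (D1), this gives (D2) for all $t\geq0$. The statement for $V$ follows because $V$ is comparable to $V_\tau$.
\end{proof}

\subsection{A uniform equidistribution estimate}

We next make the dependence on the starting point in Proposition \ref{EMMprop}(1) explicit.

\begin{lemma}\label{equi}
Let $\Phi\subset C_c(\cM)$ be finite and let $\eta>0$. There are a finite union $\cN$ of proper affine invariant submanifolds of $\cM$, and a drift function $F\geq V$ bounded on compact subsets of $\cM\setminus\cN$, such that
\[
\left|\int_0^T\!\!\int_0^1\phi(g_tu_sy)\,ds\,dt-T\mu(\phi)\right|\leq\eta T+C_{\Phi,\eta}F(y)
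\]
for all $\phi\in\Phi$, $y\in\cM$ and $T\geq0$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{EMMprop}(1) to each $\phi\in\Phi$, with $\eta/2$ in place of $\eta$. Let $\cN_1,\dots,\cN_p$ be all the submanifolds obtained, let $\cN$ be their union, and put $F=V+\sum_if_{\cN_i}$.

Let $S>0$ bound every $|\phi|$, and put $L=4SC_F/\eta$, with $C_F$ as in \eqref{discrete}. The closure $Q$ of $\cM\cap\{F\leq L\}$ is a compact subset of $\cM\setminus\cN$. Choose $\tau$ large enough for this $Q$, with $m=e^{2\tau}$ an integer.

The integral over $j\tau\leq t\leq(j+1)\tau$ is the average, over $0\leq k<m^j$, of the integrals over $0\leq t\leq\tau$ based at the points $g_{j\tau}u_{k/m^j}y$. By \eqref{discrete}, the proportion of these points lying outside $Q$ is at most $C_F(1+e^{-\gamma j\tau}F(y))/L$. This time interval thus contributes an error of at most
\[
\frac{\eta\tau}{2}+\frac{2S\tau C_F}{L}\big(1+e^{-\gamma j\tau}F(y)\big)\leq\eta\tau+\eta\tau e^{-\gamma j\tau}F(y).
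\]
We sum over $j$. The last, incomplete, interval contributes at most $2S\tau$.
\end{proof}

The set $\cN$ is closed and invariant, so it does not meet $Gx$. Hence
\begin{equation}\label{finite}
F(gx)<\infty\quad\text{for all }g\in G.
\end{equation}
Applying the lemma at $x$ to functions $0\leq\phi\leq V$, and using (D2) for $V$, shows that $\mu(V)<\infty$. By Proposition \ref{EMA}(1), the left side of \eqref{SV} therefore defines a non-zero $G$-invariant Radon measure on $\R^2\setminus\{0\}$. Such a measure is a multiple of Lebesgue measure, which justifies the definition of $c$.

\subsection{The perturbed operators}

For small $\e>0$ set
\[
N=\lceil\exp(2\e^{-9/5})\rceil,\qquad T=\tfrac12\log N,\qquad\Lambda=\e^{-2/5}.
\]
Then $T\sim\e^{-9/5}$, and as $\e\to0$ we have
\begin{equation}\label{scales}
\e^2T\to0,\qquad\Lambda=o(T),\qquad\Lambda^{-1}=o(\e^2T).
\end{equation}
For $y\in\cM$ and $0\leq k<N$, put $I_k=[k/N,(k+1)/N]$ and $y_k=g_Tu_{k/N}y$. By \eqref{commute},
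\begin{equation}\label{markov}
g_{T+t}u_{(k+s)/N}\,y=g_tu_s\,y_k .
\end{equation}
The set of parameters which escape by time $T$ is
\[
E(y)=\{s\in[0,1]:\ \ell(g_tu_sy)<\e\text{ for some }t\in[0,T]\}.
\]
On non-negative functions $w$ on $\cM$ we define the averaging operator $\cL w(y)=N^{-1}\sum_kw(y_k)$ and its two perturbations
\[
\cL_+w(y)=\frac1N\sum_{k:\,I_k\not\subset E(y)}w(y_k),\qquad
\cL_-w(y)=\frac1N\sum_{k:\,I_k\cap E(y)=\emptyset}w(y_k).
\]
Clearly $\cL_-w\leq\cL_+w\leq\cL w$.

\section{An asymptotic formula for the mass lost in one step}

The aim of this section is the following estimate.

\begin{prop}\label{onestep}
Let $\eta>0$. There are a finite union $\cN$ of proper affine invariant submanifolds of $\cM$, and a drift function $F\geq V$ bounded on compact subsets of $\cM\setminus\cN$, with the following property. For all sufficiently small $\e$, and all $y\in\cM$ with $F(y)\leq\Lambda$,
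\[
1-(c+\eta)\e^2T\leq\cL_-1(y)\leq\cL_+1(y)\leq1-(c-\eta)\e^2T .
\]
\end{prop}

It is enough to prove this for $\eta<1$, with $C\eta$ in place of $\eta$ in the conclusion.

For $v=(a,b)$ with $b>0$ we write $b_v=b$ and $s_v=a/b$. We associate with $v$ the interval
\[
\Delta(v)=\{s:\ |s-s_v|<\e^2/(2b_v^2)\},
\]
of length $\e^2b_v^{-2}$. We shall see that $E(y)$ is essentially a union of such intervals. We must estimate the sum of their lengths, and show that they seldom overlap.

Fix a continuous function $\psi\geq0$ with $\int\psi=1$, supported in $\{(a,b):e^{-1}\leq b\leq1,\ |a|\leq b\}$. Put $\widehat\psi(y)=\sum_{v\in Z(y)}\psi(v)$. Then $\mu(\widehat\psi)=c$ and $\widehat\psi\leq C\ell^{-11/10}\leq CV$. Since $g_tu_sv=(e^t(a-sb),e^{-t}b)$, a change of variables gives
\begin{equation}\label{weight}
\int_\R\int_\R\psi(g_tu_sv)\,ds\,dt=b_v^{-2}.
\end{equation}
The integrand vanishes unless
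\begin{equation}\label{support}
\log b_v\leq t\leq\log b_v+1\quad\text{and}\quad|s-s_v|\leq e^{-2t}\leq b_v^{-2}.
\end{equation}

We call a vector $v=(a,b)\in Z(y)$
\begin{itemize}
\item \emph{low} if $0<b<1$ and $|a|\leq2$;
\item \emph{marginal} if $b\geq1$ and $s_v$ is within $b^{-2}$ of $0$ or $1$;
\item \emph{interior} if $b\geq1$ and $b^{-2}<s_v<1-b^{-2}$.
\end{itemize}
By \eqref{support}, if $\psi(g_tu_sv)\neq0$ for some $t\geq0$ and $s\in[0,1]$, then $v$ is of one of these three types and $b_v\geq e^{-1}$. For an interior vector, the whole of the integral \eqref{weight} comes from $s\in[0,1]$ and $t\geq0$.

\begin{lemma}\label{count}
Let $y\in\cM$ and $B\geq1$.
\begin{enumerate}
\item There are at most $C\ell(y)^{-11/10}$ low vectors.
\item The sum of $b_v^{-2}$ over all marginal vectors is at most $CV(y)$.
\item The sum of $b_v^{-2}$ over interior vectors with $b_v\leq B$ is at most $C(\log B+V(y))$.
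\item There are at most $CB^2V(y)$ marginal or interior vectors with $b_v\leq B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Proposition \ref{EMA}(1).

For (2), suppose that $|s_v|\leq b_v^{-2}$ and $e^j\leq b_v<e^{j+1}$. Then $|g_jv|\leq3$. The number of such $v$ is therefore at most $C\ell(g_jy)^{-11/10}\leq Ce^{11j/10}V(y)$. We multiply by $e^{-2j}$ and sum over $j\geq0$. Vectors with $s_v$ near $1$ are handled by replacing $y$ with $u_1y$.

By \eqref{weight} and (D2), the sum of $b_v^{-2}$ over interior vectors with $e^j\leq b_v<e^{j+1}$ is at most
\[
\int_j^{j+2}\!\!\int_0^1\widehat\psi(g_tu_sy)\,ds\,dt\leq C\big(1+e^{-\gamma j}V(y)\big).
\]
Summing over $0\leq j\leq\log B$ proves (3). The same bound shows that there are at most $Ce^{2j}V(y)$ such vectors. Together with (2), this proves (4).
\end{proof}

The function $\widehat\psi$ need not be continuous, since parallel saddle connections may cease to be parallel under a perturbation. The next lemma shows that within $\cM$ this happens only on a null set.

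\begin{lemma}\label{continuity}
For $\mu$-almost every $y$, the following holds whenever $y_n\to y$ in $\cM$. With each $v\in Z(y)$ one can associate vectors $v_n\in Z(y_n)$ converging to $v$, in such a way that every bounded sequence $w_n\in Z(y_n)$ agrees along a subsequence with one of the sequences $(v_n)$.
\end{lemma}

\begin{proof}
Away from a closed null set of self-intersections, $\cM$ is locally the area one locus of a linear subspace in period coordinates, and $\mu$ is in the Lebesgue class. Given two integral relative homology classes, the determinant of their holonomy vectors is a quadratic form on this subspace. It vanishes either identically or on a null set. There are countably many pairs of classes. So for almost every $y$, any two classes with parallel holonomy at $y$ have parallel holonomy at all nearby points of $\cM$. Fix such a $y$.

We use two standard facts, both seen by transporting a triangulation of $y$ by saddle connections to nearby surfaces. First, a saddle connection of $y$ persists on $y_n$ for large $n$. Second, saddle connections $\sigma_n$ of $y_n$ of bounded length converge along a subsequence to a chain $\sigma^1,\dots,\sigma^p$ of saddle connections of $y$, all pointing in the same direction. Along this subsequence, $\sigma_n$ is eventually homologous to $\sum_i\sigma^i$.

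For $v\in Z(y)$, choose a saddle connection $\sigma_v$ with holonomy $v$. Let $v_n\in Z(y_n)$ point in the direction which $\sigma_v$ has on $y_n$. Then the direction of $v_n$ converges to that of $v$, and $\limsup|v_n|\leq|v|$.

Now let $w_n\in Z(y_n)$ be bounded. Pass to a subsequence with a limiting chain as above, and let $v\in Z(y)$ point in the direction of the chain. By the choice of $y$, each $\sigma^i$ remains parallel to $\sigma_v$ on $y_n$. Hence $w_n=v_n$ for large $n$. Moreover $|w_n|$ tends to the total length of the chain, which is at least $|v|$. So $w_n\to v$. Applying this to arbitrary subsequences of $(v_n)$ shows also that $v_n\to v$ for each $v\in Z(y)$.
\end{proof}

Given $R\geq1$ and $\rho>0$, we call a vector $v\in Z(y)$ with $b_v>0$ \emph{isolated} if there is no other $w\in Z(y)$ with
\begin{equation}\label{isolated}
b_v/R\leq b_w\leq b_v\quad\text{and}\quad|s_w-s_v|\leq\rho\,b_v^{-2}.
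\end{equation}
This property is unchanged when $g_tu_s$ is applied to both $y$ and $v$. Let $\widehat\psi_{R,\rho}(y)$ be the sum of $\psi(v)$ over isolated vectors.

\begin{lemma}\label{test}
For each $\eta>0$ there are $R\geq1$, $\rho>0$ and non-negative functions $\phi_\pm\in C_c(\cM)$ such that
\[
\widehat\psi\leq\phi_++\eta V,\qquad\mu(\phi_+)\leq c+\eta,
\]
and
\[
\phi_-\leq\widehat\psi_{R,\rho},\qquad\phi_-\leq\eta R^2,\qquad\mu(\phi_-)\geq c-C\eta .
\]
\end{lemma}

\begin{proof}
We have $\widehat\psi\leq C\ell^{1/10}V$. So there is $\chi\in C_c(\cM)$ with $0\leq\chi\leq1$ and $(1-\chi)\widehat\psi\leq\eta V$. The function $\chi\widehat\psi$ is bounded and compactly supported. By Lemma \ref{continuity} it is continuous almost everywhere. It therefore has a majorant $\phi_+\in C_c(\cM)$ with $\mu(\phi_+)\leq c+\eta$.

Next choose $R\geq1$ with $\sup\chi\widehat\psi\leq\eta R^2$. The set $Z(y)$ is locally finite, and its vectors in the upper half plane have distinct slopes. Hence $\widehat\psi_{R,\rho}$ increases pointwise to $\widehat\psi$ as $\rho\to0$, and we may choose $\rho$ so that
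\[
\mu(\chi\widehat\psi_{R,\rho})\geq\mu(\chi\widehat\psi)-\eta\geq c-\eta\mu(V)-\eta .
\]
The conditions \eqref{isolated} are closed. Thus, in the situation of Lemma \ref{continuity}, if $v$ is isolated then so is $v_n$ for large $n$. It follows that $\chi\widehat\psi_{R,\rho}$ agrees almost everywhere with its lower semicontinuous envelope. The envelope is an increasing limit of non-negative functions in $C_c(\cM)$, and we take $\phi_-$ sufficiently far along this sequence.
\end{proof}

We now fix $\eta$ and the objects provided by Lemma \ref{test}. We take $\cN$ and $F$ from Lemma \ref{equi}, applied to $\{\phi_+,\phi_-\}$. None of these depends on $\e$. In the next two lemmas $\e$ is sufficiently small in terms of $\eta$, and $y\in\cM$ satisfies $F(y)\leq\Lambda$. In particular,
\[
V(y)\leq\Lambda\qquad\text{and}\qquad\ell(y)\geq\e^{1/3}.
\]

\begin{lemma}\label{upper}
At most $(c+C\eta)\e^2TN$ of the intervals $I_k$ meet $E(y)$.
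\end{lemma}

\begin{proof}
Let $s\in E(y)$. There are $t\in[0,T]$ and $v=(a,b)\in Z(y)$ with $b\geq0$ and $|g_tu_sv|<\e$. Consequently
\[
|a-sb|<\e,\qquad b<\e e^T,\qquad b\,|a-sb|<\e^2/2 .
\]
Since $\ell(y)\leq|v|\leq|a-sb|+2b$, we have $b\geq\ell(y)/4$. So $s\in\Delta(v)$, and $v$ is low, marginal or interior.

The interval $\Delta(v)$ meets at most a proportion $\e^2b_v^{-2}+2/N$ of the $I_k$. We sum this bound over the possible vectors $v$, using Lemma \ref{count}. The low vectors contribute at most
\[
C\ell(y)^{-11/10}\big(\e^2\ell(y)^{-2}+N^{-1}\big)\leq C\e^{2-31/30}=o(\e^2T).
\]
For the other vectors, the terms $2/N$ add up to at most $CN^{-1}(\e e^T)^2\Lambda=C\e^2\Lambda$. The terms $\e^2b_v^{-2}$ with $v$ marginal also add up to at most $C\e^2\Lambda$. Finally, by \eqref{weight}, Lemmas \ref{equi} and \ref{test}, and (D2) for $V$,
\[
\sum_{\substack{v\text{ interior}\\ b_v<\e e^T}}b_v^{-2}
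\leq\int_0^T\!\!\int_0^1(\phi_++\eta V)(g_tu_sy)\,ds\,dt
\leq(c+C\eta)T+C_\eta\Lambda .
\]
The lemma follows, since $\Lambda=o(T)$.
\end{proof}

\begin{lemma}\label{lower}
At least $(c-C\eta)\e^2TN$ of the intervals $I_k$ are contained in $E(y)$.
\end{lemma}

\begin{proof}
Put $T'=T-\log(2/\e)$. Let $\cG$ be the set of isolated interior vectors $v$ with $b_v\leq e^{T'}$ such that $\Delta(v)$ is disjoint from $\Delta(w)$ for every interior $w$ with $b_w<b_v/R$.

We first check that $\Delta(v)\subset E(y)$ for $v\in\cG$. As $v$ is interior, $\Delta(v)\subset[0,1]$. Define $t\in[0,T]$ by $e^t=\sqrt2\,b_v/\e$. For $s\in\Delta(v)$, the second coordinate of $g_tu_sv$ equals $\e/\sqrt2$, and the first is smaller in absolute value. So $\ell(g_tu_sy)<\e$.

Next, the intervals $\Delta(v)$ with $v\in\cG$ are pairwise disjoint. Suppose that two of them meet, with $b_w\leq b_v$. The definition of $\cG$ forces $b_w\geq b_v/R$. Then
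\[
|s_w-s_v|<\e^2b_w^{-2}\leq\e^2R^2b_v^{-2}.
\]
Once $\e^2R^2\leq\rho$, this contradicts the isolation of $v$.

Each $\Delta(v)$ with $v\in\cG$ contains at least $N\e^2b_v^{-2}-2$ of the $I_k$. By Lemma \ref{count}(4), $\#\cG\leq C\e^2N\Lambda=o(\e^2TN)$. It therefore remains to prove that
\begin{equation}\label{goal}
\sum_{v\in\cG}b_v^{-2}\geq(c-C\eta)T .
\end{equation}

For $0\leq t\leq T'$ define
\[
O_t=\bigcup_{\substack{w\text{ interior}\\ b_w\leq e^t/R}}\{s:\ |s-s_w|\leq\e^2b_w^{-2}+e^{-2t}\}.
\]
A given $w$ occurs only for $t\geq\log(Rb_w)$. Hence, by Lemma \ref{count}(3),
\[
\int_0^{T'}|O_t|\,dt\leq\big(2\e^2T+R^{-2}\big)\sum_{\substack{w\text{ interior}\\ b_w\leq e^T}}b_w^{-2}\leq CR^{-2}T .
\]
Here we used $\e^2T\to0$ and $\Lambda\leq T$. The constant $C$ does not depend on $\eta$ or $R$. Since $\phi_-\leq\eta R^2$, Lemma \ref{equi} now gives
\begin{equation}\label{trimmed}
\int_0^{T'}\!\!\int_{[0,1]\setminus O_t}\phi_-(g_tu_sy)\,ds\,dt\geq cT'-C\eta T-C_\eta\Lambda .
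\end{equation}

On the other hand, $\phi_-(g_tu_sy)$ is at most the sum of $\psi(g_tu_sv)$ over the isolated vectors $v\in Z(y)$. Suppose that an isolated interior vector $v$ contributes at some $t\leq T'$ and $s\notin O_t$. By \eqref{support}, $b_v\leq e^t$ and $|s-s_v|\leq e^{-2t}$. If $\Delta(v)$ met $\Delta(w)$ for some interior $w$ with $b_w<b_v/R$, we would have $s\in O_t$. Hence $v\in\cG$.

By \eqref{weight} and Lemma \ref{count}(1) and (2), the low and marginal vectors together contribute at most $CV(y)$ to the integral. The left side of \eqref{trimmed} is thus at most $\sum_{v\in\cG}b_v^{-2}+C\Lambda$. As $T'\sim T$ and $\Lambda=o(T)$, we obtain \eqref{goal}.
\end{proof}

Proposition \ref{onestep} follows from Lemmas \ref{upper} and \ref{lower}.

\section{Escape rates for horocycle arcs}

We now iterate the estimate of the previous section. For $y\in\cM$ put
\[
p_\e(y,t)=\big|\{s\in[0,1]:\ \ell(g_\tau u_sy)\geq\e\text{ for }0\leq\tau\leq t\}\big|.
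\]
For the rest of the paper we fix $0<\eta<\min(1,c/3)$, and take $F$ and $\cN$ from Proposition \ref{onestep}.

\begin{thm}\label{horo}
There is $\e_0>0$ such that for all $\e<\e_0$, $y\in\cM$ and $t\geq0$,
\[
p_\e(y,t)\leq(1+\eta)\Big(1+\frac{F(y)}\Lambda\Big)e^{-(c-3\eta)\e^2t}.
\]
If moreover $F(y)\leq\Lambda$, then $p_\e(y,t)\geq(1-\eta)e^{-(c+3\eta)\e^2t}$.
\end{thm}

Proposition \ref{onestep} says nothing about surfaces where $F$ is large. We deal with these by means of a weight adapted to the size of the hole. Put
\[
W=1+F/\Lambda,\qquad K=\{y\in\cM:F(y)\leq\Lambda\},
\]
and
\[
\lambda_+=1-(c-2\eta)\e^2T,\qquad\lambda_-=1-(c+2\eta)\e^2T .
\]

\begin{prop}\label{eigen}
For all sufficiently small $\e$ we have, everywhere on $\cM$,
\[
\cL_+W\leq\lambda_+W\qquad\text{and}\qquad\cL_-1_K\geq\lambda_-1_K .
\]
\end{prop}

\begin{proof}
By \eqref{discrete}, $\cL F\leq C_\eta(1+e^{-\gamma T}F)$. For $y\in K$, this and \eqref{scales} show that $\cL F(y)/\Lambda\leq\eta\e^2T$ when $\e$ is small. Proposition \ref{onestep} then gives
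\begin{align*}
\cL_+W(y)&\leq\cL_+1(y)+\cL F(y)/\Lambda\leq\lambda_+\leq\lambda_+W(y),\\
\cL_-1_K(y)&\geq\cL_-1(y)-\cL F(y)/\Lambda\geq\lambda_- .
\end{align*}
For $y\notin K$ the second claim is trivial. In this case $F(y)>\Lambda$, so $\cL F(y)\leq F(y)/2$ for small $\e$. Therefore
\[
\cL_+W(y)\leq1+\frac{F(y)}{2\Lambda}\leq\frac34W(y)\leq\lambda_+W(y).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{horo}]
By \eqref{markov}, the part of $I_k$ surviving until time $T+t$ has measure at most $p_\e(y_k,t)/N$. Equality holds if $I_k\cap E(y)=\emptyset$, and nothing survives if $I_k\subset E(y)$. By induction and Proposition \ref{eigen},
\[
\lambda_-^n1_K(y)\leq\cL_-^n1(y)\leq p_\e(y,nT)\leq\cL_+^n1(y)\leq\lambda_+^nW(y).
\]
Since $\e^2T\to0$, for small $\e$ we have
\begin{equation}\label{lambda}
e^{-(c+3\eta)\e^2T}\leq\lambda_-\leq\lambda_+\leq e^{-(c-3\eta)\e^2T}.
\end{equation}
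For $nT\leq t\leq(n+1)T$ we use the monotonicity of $p_\e(y,\cdot)$. This costs a factor $e^{O(\e^2T)}$, which tends to one.
\end{proof}

\section{Proof of Theorem \ref{escape}}

We pass from horocycles to circles by dividing the circle into short arcs.

\begin{lemma}\label{arcs}
There are $t_0>0$, a partition of the circle into finitely many equal arcs $\Theta_i$, surfaces $x_i\in Gx$, and diffeomorphisms $s_i:\Theta_i\to[0,1]$ with the following properties. The function $|\Theta_i|\,s_i'$ takes values in $[(1+\eta)^{-1},1+\eta]$, and
\[
\frac1{1+\eta}\leq\frac{\ell(g_tr_\theta x)}{\ell(g_{t-t_0}u_{s_i(\theta)}x_i)}\leq1+\eta\qquad\text{for }\theta\in\Theta_i,\ t\geq0 .
\]
\end{lemma}

\begin{proof}
Let $\delta=2\pi/m$ for a large integer $m$, and let $\Theta_i=[i\delta,(i+1)\delta]$. Define
\[
e^{-2t_0}=\tan\delta,\qquad x_i=g_{t_0}r_{i\delta}x,\qquad s_i(i\delta+\alpha)=\frac{\tan\alpha}{\tan\delta}.
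\]
By \eqref{commute}, $g_tr_\theta x=h\,g_{t-t_0}u_{s_i(\theta)}x_i$, where $h$ is within $O(\delta)$ of the identity, uniformly in $t\geq0$. Both claims therefore hold for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{escape}]
Take $\e<e^{-t_0}\ell(x)$, so that no direction escapes by time $t_0$. Put $\e_+=(1+\eta)\e$ and $\e_-=\e/(1+\eta)$. For $t\geq t_0$, Lemma \ref{arcs} gives
\[
\frac1{1+\eta}\min_ip_{\e_+}(x_i,t-t_0)\leq P_\e(x,t)\leq(1+\eta)\max_ip_{\e_-}(x_i,t-t_0).
\]
By \eqref{finite} the finitely many numbers $F(x_i)$ are finite, and so $F(x_i)/\Lambda\to0$ as $\e\to0$. We may therefore apply both parts of Theorem \ref{horo}. Since also $\e^2t_0\to0$, for small $\e$ we obtain
\[
(1-C\eta)e^{-(c+C\eta)\e^2t}\leq P_\e(x,t)\leq(1+C\eta)e^{-(c-C\eta)\e^2t}.
\]
These inequalities hold for $t\leq t_0$ as well, because there $P_\e(x,t)=1$. As $\eta$ can be taken arbitrarily small, the theorem is proved.
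\end{proof}

\section{Proof of Theorem \ref{dimension}}

Once more we treat horocycle arcs first. For $y\in\cM$ let
\[
S_\e(y)=\{s\in[0,1]:\ \ell(g_tu_sy)\geq\e\text{ for all }t\geq0\}.
\]
One step of our operators takes time $T$ and expands the parameter $s$ by $e^{2T}$. This accounts for the factor $1/2$ in the theorem.

\begin{prop}\label{horodim}
There is $\e_0>0$ such that the following hold for all $\e<\e_0$ and $y\in\cM$.
\begin{enumerate}
\item If $F(y)<\infty$, then $\overline{\dim}_BS_\e(y)\leq1-(c-3\eta)\e^2/2$.
\item If $F(y)\leq\Lambda$, then $\dim_HS_\e(y)\geq1-(c+3\eta)\e^2/2$.
\end{enumerate}
\end{prop}

\begin{proof}
If $s\in S_\e(y)\cap I_k$, then $I_k\not\subset E(y)$, and $Ns-k\in S_\e(y_k)$ by \eqref{markov}. By induction, $S_\e(y)$ is covered by
\[
N^n\cL_+^n1(y)\leq(N\lambda_+)^nW(y)
\]
intervals of length $N^{-n}$. Its upper box dimension is thus at most $1+\log\lambda_+/(2T)$. Part (1) follows from \eqref{lambda}.

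For (2), put $m=\lceil N\lambda_-\rceil$. By Proposition \ref{eigen}, for each $z\in K$ we can select $m$ indices $k$ such that $I_k\cap E(z)=\emptyset$ and $z_k\in K$. Start from $y$ and repeat this selection inside each selected interval. We obtain nested families of $m^n$ closed $N$-adic intervals of length $N^{-n}$. By \eqref{markov}, the limit set lies in $S_\e(y)$.

Give mass $m^{-n}$ to each interval of the $n$th family. Any interval of length at most $N^{-n}$ then has mass at most $3m^{-n}$. The mass distribution principle yields
\[
\dim_HS_\e(y)\geq\frac{\log m}{\log N}\geq1+\frac{\log\lambda_-}{2T},
\]
and we apply \eqref{lambda} again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dimension}]
We keep the notation of section 6. For small $\e$, Lemma \ref{arcs} gives
\[
S_{\e_+}(x_i)\subset s_i\big(J_\e(x)\cap\Theta_i\big)\subset S_{\e_-}(x_i).
\]
The maps $s_i$ preserve dimension. So Proposition \ref{horodim} gives
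\begin{equation}\label{sandwich}
1-\frac{(c+3\eta)\e_+^2}{2}\leq\dim_HJ_\e(x)\leq\overline{\dim}_BJ_\e(x)\leq1-\frac{(c-3\eta)\e_-^2}{2}.
\end{equation}

Now let $N$ and $T$ be the parameters belonging to $\e_-$. The set $s_i(\widetilde J_\e(x)\cap\Theta_i)$ is covered by countably many affine images of the sets
\[
S_{\e_-}(g_{nT}u_{k/N^n}x_i),\qquad n\geq0,\quad0\leq k<N^n .
\]
By \eqref{finite}, Proposition \ref{horodim}(1) applies to all of these, with the same $\e_0$. Since $\widetilde J_\e(x)$ contains $J_\e(x)$, the bounds \eqref{sandwich} hold for $\dim_H\widetilde J_\e(x)$ too. Letting $\e\to0$ and then $\eta\to0$ proves the theorem.
\end{proof}

\begin{remark}\label{uniform}
In the proof of Lemma \ref{upper} one may take $F=V$, and bound the sum over interior vectors by Lemma \ref{count}(3). This gives $\cL_-1\geq1-C\e^2T$ on $\{V\leq\Lambda\}$, without using \cite{EMM}. The rest of the argument, with $\eta$ fixed, shows that
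\[
\dim_HJ_\e(x)\geq1-C\e^2\qquad\text{whenever }\e\leq\e_1\ell(x)^3,
\]
where $C$ and $\e_1$ depend only on the stratum.
\end{remark}

\section{Proof of Theorem \ref{ambient}}

The additional ingredient is that no direction in $\cM$ expands faster than the horocycle direction. A tangent vector $\zeta$ at $y$ is a relative cohomology class with values in $\R^2$. Define
\[
\|\zeta\|_y=\sup_\sigma\frac{|\zeta(\sigma)|}{|\mathrm{hol}_y(\sigma)|},
\]
where $\sigma$ runs over the saddle connections of $y$. The following is proved in \cite[\S 2.2]{AGY}.

\begin{prop}[Avila, Gou\"ezel, Yoccoz]\label{finsler}
This formula defines a continuous Finsler metric, for which $\log\ell$ is $1$-Lipschitz.
\end{prop}

It is immediate from the definition that, for $t\geq0$, the map $g_t$ expands this metric by at most $e^{2t}$.

\begin{proof}[Proof of Theorem \ref{ambient}]
Write $d=\dim\cM$. For the lower bound, choose a small closed $(d-1)$-dimensional disc $Y\subset\cM\setminus\cN$ transverse to the flow $u_s$. For small $\e$ we have $F\leq\Lambda$ on $Y$. By Proposition \ref{horodim}(2), every fibre over $Y$ of the set
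\[
\{(y,s)\in Y\times[0,1]:\ s\in S_\e(y)\}
\]
has dimension at least $1-(c+3\eta)\e^2/2$. By Marstrand's slicing theorem \cite[Corollary 7.12]{Fal}, the dimension of the set is at least this number plus $d-1$. The map $(y,s)\mapsto u_sy$ is an immersion in period coordinates, and it sends the set into $\cM_\e$. Hence
\[
\dim_H\cM_\e\geq d-(c+3\eta)\e^2/2 .
\]

For the upper bound we may discard $\cN$ and the self-intersection locus of $\cM$, since they have dimension at most $d-1$. What remains is a countable union of closed coordinate balls $Q$, each lying in the interior of a slightly larger closed coordinate ball $Q'\subset\cM\setminus\cN$. Fix such a pair. Put $\e'=e^{-\eta}\e$, and suppose that $\e'$ is less than the number $\e_0$ of Theorem \ref{horo}, which does not depend on $Q$. Define
\[
D_t=\{z\in Q':\ \ell(g_\tau z)\geq\e'\text{ for }0\leq\tau\leq t\}.
\]
On $Q'$ the Finsler metric is comparable to the Euclidean one. So by Proposition \ref{finsler} there is $\delta>0$ such that, for every $t\geq0$, the set $D_t$ contains the Euclidean $\delta e^{-2t}$-neighbourhood of $\cM_\e\cap Q$.

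The function $F$ is bounded on $Q''=\bigcup_{0\leq s\leq1}u_{-s}Q'$. By the invariance of $\mu$ and Theorem \ref{horo},
\[
\mu(D_t)=\int_\cM\big|\{s\in[0,1]:u_sy\in D_t\}\big|\,d\mu(y)
\leq\sup_{y\in Q''}p_{\e'}(y,t)\leq C_{Q',\eta}\,e^{-(c-3\eta)\e'^2t}.
\]
Since $\mu$ has a smooth positive density on $Q'$, this bound on the volume of neighbourhoods gives
\[
\overline{\dim}_B(\cM_\e\cap Q)\leq d-(c-3\eta)e^{-2\eta}\e^2/2 .
\]
Taking the union over the balls $Q$, the same bound holds for $\dim_H\cM_\e$. We conclude by letting $\e\to0$ and then $\eta\to0$.
\end{proof}

\end{document}
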